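\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,dsfont}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\1}{\mathds{1}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Local law and eigenvector delocalization\\ for random Toeplitz matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the $N\times N$ symmetric Toeplitz matrix whose i.i.d.\ input either has finite variance or is attracted to an $\alpha$-stable law with $1<\alpha<2$. We prove a local law: in any bounded range of energies, the limiting eigenvalue distribution counts the eigenvalues in all intervals of length at least $N^{-1+\eps}$. This scale is optimal up to $\eps$. We also show that in each such interval most eigenvectors carry all but a polynomially small part of their mass on coordinates of size at most $N^{-1/2+\eps}$. No smoothness of the entries is assumed, so random signs are included. The proof uses no self-consistent equation.
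\end{abstract}

\section{Introduction}

A Toeplitz matrix appears whenever a translation invariant linear system is observed through a finite window. Its random symmetric version is built from only $N$ independent variables, each repeated along a whole diagonal. It is therefore a basic test case for spectral methods outside the mean-field setting.

The global behavior of the spectrum is known. For entries of finite variance, the empirical eigenvalue distribution converges to a deterministic universal limit \cite{BDJ,HM}. Sen and Vir\'ag showed that this limit has a bounded density \cite{SV1} and found the asymptotics of the top eigenvalue \cite{SV2}. For heavy-tailed entries, Biswas and Sen \cite{BS} proved convergence to a random limit, which they described through an operator on $\ell^2(\Z)$.

The usual first step beyond the global scale is a \emph{local law}, which says that the limit remains accurate on intervals only slightly longer than the eigenvalue spacing. For Wigner matrices, such a law and the delocalization of eigenvectors go back to \cite{ESY}. For heavy-tailed Wigner matrices with $1<\alpha<2$, see \cite{BG,ALY}; for $\alpha<1$ a localized phase appears \cite{BG,ABL}. These proofs remove a row of the matrix and derive an equation for the resolvent. In a symmetric Toeplitz matrix the first row determines all the others, and \cite{BS} points to the failure of resolvent analysis as the obstacle to finer results. The microscopic statistics are the subject of a conjecture in \cite{SV2} and of numerical work \cite{Bog}, but we are not aware of a local law for this ensemble in the literature. The closest result is the bound on the expected density in \cite{SV1}, whose proof uses Gaussian entries in order to have independent Fourier coefficients with a density.

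In this article we prove a local law down to the optimal scale, together with the delocalization of most eigenvectors. In the Fourier basis, the matrix can be cut into diagonal blocks at a small cost in rank. Our main observation is that the first $K$ diagonals of the Toeplitz matrix shift the spectra of blocks of size about $N/K$ by smooth and nearly independent amounts, even when the entries are discrete. The shifts have size about $(K/N)^{1/\alpha}$, with $\alpha=2$ in the case of finite variance. They exceed the eigenvalue spacing $K/N$ of a block precisely when $\alpha>1$. Eigenvalues of different blocks then cannot pile up at the same energy, and this can be iterated over the block size.

We now describe the model. Let $(a_k)_{k\ge0}$ be i.i.d.\ real random variables, not necessarily centered, that satisfy one of the following.
\begin{itemize}
\item[(F)] $0<\mathrm{Var}(a_0)<\infty$. We set $\alpha=2$ and $c_N=(N\,\mathrm{Var}(a_0))^{1/2}$.
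\item[(H)] $\P(|a_0|\ge t)$ is regularly varying of index $-\alpha$ with $1<\alpha<2$, and $\P(a_0\ge t)/\P(|a_0|\ge t)$ converges as $t\to\infty$. We set $c_N=\inf\{t:\P(|a_0|\ge t)\le 1/N\}$.
\end{itemize}
Throughout, $N$ is large. Write $[N]=\{0,\dots,N-1\}$, $b_k=a_k/c_N$ and
\[
T_N=(b_{|k-l|})_{k,l\in[N]}.
\]
Let $(\lambda_j)_{j\in[N]}$ be the eigenvalues of $T_N$, let $(\psi_j)_{j\in[N]}$ be any corresponding orthonormal eigenbasis, and let $\mu_N=N^{-1}\sum_j\delta_{\lambda_j}$.

We use the global laws in the following form. Under (F), $\mu_N$ converges weakly almost surely to a deterministic probability measure $\nu$ \cite[Theorem 1.1]{BDJ}. Under (H), $\mu_N$ converges in distribution, for the weak topology, to a random probability measure $\nu$ \cite[Theorem 1.2]{BS}. In the second case, whenever $\mu_N$ and $\nu$ are compared, we realize them on any one probability space on which the convergence is almost sure. Such a space exists by Skorokhod's theorem.

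For $0<\eps<1$ and $R\ge1$, let $\mathcal I_N=\mathcal I_N(\eps,R)$ be the set of intervals $I\subseteq[-R,R]$ of length $|I|\ge N^{-1+\eps}$. Our main result is the following.

\begin{theorem}\label{thm:local}
Assume (F) or (H). Then $\nu$ almost surely has a continuous density $\rho$, and for all $\eps$ and $R$,
\[
\sup_{I\in\mathcal I_N}\ \Bigl|\frac{\#\{j:\lambda_j\in I\}}{N|I|}-\frac1{|I|}\int_I\rho(E)\,dE\Bigr|\longrightarrow0\qquad\text{in probability.}
\]
\end{theorem}

The statement fails for intervals of length $o(1/N)$, as one sees by centering the interval at an eigenvalue. Behind Theorem \ref{thm:local} are two quantitative estimates. Put
\[
P_\eta(x)=\frac{\eta}{\pi(x^2+\eta^2)},\qquad \rho_N(E,\eta)=\mu_N*P_\eta(E)=\frac1{\pi N}\,\mathrm{Im}\tr\,(T_N-E-i\eta)^{-1}.
\]

\begin{theorem}\label{thm:quant}
Assume (F) or (H), and fix $\eps,R,D>0$ and $p\ge1$. There is a constant $C$ such that the following hold.
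\begin{enumerate}
\item[(a)] With probability at least $1-CN^{-D}$, no interval of length $1/N$ in $[-R,R]$ contains more than $N^\eps$ eigenvalues.
\item[(b)] For $1/N\le\eta\le1/2$,
\[
\Bigl\|\sup_{|E|\le1/\eta}|\rho_N(E,\eta)-\rho_N(E,2\eta)|\Bigr\|_{L^p}\le C\eta^{-\eps}\Bigl(\frac1{\sqrt{N\eta}}+\eta^{1-1/\alpha}\Bigr).
\]
\end{enumerate}
\end{theorem}

The term $(N\eta)^{-1/2}$ is the size of the fluctuations for independent points. Under (F) it is the dominant term for all $\eta\le N^{-1/2}$. The next theorem concerns eigenvectors in the standard basis.

\begin{theorem}\label{thm:vec}
Assume (F) or (H) and fix $\eps,R$. There is $c>0$ such that the following hold.
\begin{enumerate}
\item[(a)] For every $D$, with probability $1-O(N^{-D})$, all $I\in\mathcal I_N$ satisfy
\[
\frac1{N|I|}\sum_{j:\lambda_j\in I}\ \sum_{t\in[N]}|\psi_j(t)|^2\,\1_{\{|\psi_j(t)|>N^{-1/2+\eps}\}}\le N^{-c}.
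\]
\item[(b)] There is $C$ such that for every $0<\delta<1$,
\[
\limsup_{N\to\infty}\ \E\sup_{I\in\mathcal I_N}\ \max_{\mathcal S\subseteq[N],\,|\mathcal S|\le\delta N}\ \frac1{N|I|}\sum_{j:\lambda_j\in I}\ \sum_{t\in\mathcal S}|\psi_j(t)|^2\le C\delta^c .
\]
\end{enumerate}
\end{theorem}

By (a), apart from at most $N^{1-c/2}|I|$ exceptions, every eigenvector with eigenvalue in $I$ is within $\ell^2$-distance $N^{-c/4}$ of a vector of sup norm at most $N^{-1/2+\eps}$. By (b), wherever $\rho$ is positive, any $N^\eps$ consecutive eigenvectors together occupy a positive fraction of the coordinates.

Some questions are left open. Theorem \ref{thm:vec} does not bound the sup norm of every eigenvector, because our argument allows perturbations of small rank. Our method gives no local law for $\alpha\le1$, and it does not identify the statistics at scale $1/N$.

Three ingredients of the proof have precedents. That the Fourier conjugate of a Toeplitz matrix has off-diagonal blocks of small numerical rank is the basis of superfast solvers \cite{MRT,CGSXZ,BKW}. Trading a shift of the randomness for a shift of the energy is Wegner's idea \cite{Weg}. The differencing argument in Lemma \ref{lem:arith} is a variant of the one used by Cook and Nguyen \cite{CN}, following Konyagin and Schlag \cite{KS}, in their study of random trigonometric polynomials. We prove the versions that we need.

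\section{Roadmap for the proof of Theorem \ref{thm:local}}

Fix $\beta\in(1,\alpha)$. Constants $c,C$ may change from line to line and may depend on $\beta$ and on the law of $a_0$. We write $\e(\theta)=e^{2\pi i\theta}$, and $\|\theta\|_\T$ is the distance from $\theta$ to $\Z$.

\subsection{Two properties of the input sequence}

Apart from the global laws, we use the assumptions only through the next lemma. Let $\mathring b_k=b_k-\E b_k$ and $b^*=b_0-b_1$.

\begin{lemma}\label{lem:input}
\begin{enumerate}
\item[(a)] $\E|\sum_{k\in[N]}z_k\mathring b_k|^\beta\le C$ for all deterministic $z_k\in\C$ with $|z_k|\le1$.
\item[(b)] $N\,\E[\min(1,\tau^2|b^*|^2)\1_{\{|b^*|\le1\}}]\ge c\min(\tau^\beta,N)$ for all $\tau,N\ge C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Under (F), part (a) follows by computing the variance. For (b), restrict to an event $\{s\le|a_0-a_1|\le s'\}$ of positive probability, with $s>0$.

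Under (H), we have $N\P(|b_0|\ge1)\to1$. By Karamata's theorem \cite[Section 1.5]{BGT}, both $N\E[b_0^2\1_{\{|b_0|\le1\}}]$ and $N\E[|b_0|^\beta\1_{\{|b_0|>1\}}]$ are bounded. For (a), take $z_k$ real and split each $b_k$ at level $1$. Bound the centered small parts by their variance. For the centered large parts use $\E|\sum X_k|^\beta\le2\sum\E|X_k|^\beta$, which holds for independent centered variables \cite{vBE}.

For (b), note that $\P(|a_0-a_1|\ge t)\ge\frac12\P(|a_0|\ge2t)$ for $t\ge t_0$, where $t_0$ is a large constant. If $c_N/\tau\ge t_0$, Potter's bound \cite[Theorem 1.5.6]{BGT} gives $N\P(|b^*|\ge1/\tau)\ge c\tau^\beta$. Otherwise $N\P(|b^*|\ge1/\tau)\ge cN$. Since $N\P(|b^*|>1)\le C$, the claim follows.
\end{proof}

\subsection{The Fourier conjugate and its blocks}

Let $F=(N^{-1/2}\e(tx/N))_{t,x\in[N]}$ and $H=F^*T_NF$. Let $\Sigma_k=F^*S^kF$, where $S$ has ones on the first superdiagonal and zeros elsewhere. Then $H=b_0I+\sum_{k=1}^{N-1}b_k(\Sigma_k+\Sigma_k^*)$. Summing a geometric series gives
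\begin{equation}\label{eq:Sigma}
\Sigma_k(x,x)=\Bigl(1-\frac kN\Bigr)\e(kx/N),\qquad \Sigma_k(x,y)=\frac{\e(ky/N)-\e(kx/N)}{N(1-\e((y-x)/N))}\quad(x\ne y).
\end{equation}
Since $\sum_{k\in[N]}\sin(2\pi kx/N)=0$, it follows that for $x\ne y$,
\begin{equation}\label{eq:H}
H(x,y)=\frac{2i\,(u_y-u_x)}{N(1-\e((y-x)/N))},\qquad u_x=\sum_{k\in[N]}\mathring b_k\sin(2\pi kx/N).
\end{equation}

A \emph{scale} is a number $\ell=2^{-j}N\ge1$, where $j\ge0$ is an integer. The \emph{$\ell$-blocks} are the sets $[m\ell,(m+1)\ell)\cap\Z$ for integers $0\le m<N/\ell$. Each has between $\ell/2$ and $2\ell$ elements. For an $\ell$-block $J$, let $H_J$ be the principal submatrix of $H$ on $J$. Functions of $H_J$ are extended by zero to $N\times N$ matrices. Let $(v_t)_{t\in[N]}$ be the columns of $F^*$, and write $\av f=N^{-1}\sum_tf_t$ for $f\in\R^{[N]}$. Define the vector $r_J=(r_{J,t})_{t\in[N]}$ and its average by
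\[
r_{J,t}(E,\eta)=\frac N\ell\,\langle v_t,P_\eta(H_J-E)v_t\rangle,\qquad \rho_J(E,\eta)=\av r_J(E,\eta)=\frac1\ell\tr P_\eta(H_J-E).
\]
Thus $r_{J,t}(\cdot,\eta)$ is the convolution of $P_\eta$ with a measure of mass $|J|/\ell\le2$, and $0<r_{J,t}\le1/\eta$. For $J=[N]$ we write $r_N$ and $\rho_N$. This agrees with the earlier notation, and
\[
r_{N,t}(E,\eta)=\sum_j|\psi_j(t)|^2P_\eta(\lambda_j-E).
\]

We record some facts about kernels. For $0<\eta\le\sigma$,
\begin{equation}\label{eq:P}
P_\eta\le\frac\sigma\eta P_\sigma,\qquad P_\eta*P_\sigma=P_{\eta+\sigma}\le2P_\sigma,\qquad \1_{[-\eta/2,\eta/2]}\le4\eta P_\eta .
\end{equation}
Fix an even real Schwartz function $\kappa$ whose Fourier transform $\hat\kappa(\xi)=\int\kappa(s)\e(\xi s)\,ds$ equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Put $\kappa_\sigma(s)=\sigma^{-1}\kappa(s/\sigma)$. For $0<\eta\le\sigma$ there is a function $h$ with
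\begin{equation}\label{eq:low}
(P_\eta-P_{2\eta})*\kappa_\sigma=\frac\eta\sigma\,h*P_\sigma,\qquad\|h\|_{L^1(\R)}\le C .
\end{equation}
Indeed, by scaling we may take $\sigma=1$. Then $\hat h(\xi)=\eta^{-1}(e^{-2\pi\eta|\xi|}-e^{-4\pi\eta|\xi|})e^{2\pi|\xi|}\hat\kappa(\xi)$ is supported in $[-2,2]$ and is Lipschitz uniformly in $\eta$. Hence $(1+|s|)h(s)$ is bounded in $L^2$, and so $h$ is bounded in $L^1$.

\subsection{Three estimates}

Our estimates involve an auxiliary parameter $n\ge2$, which will be either $N$ or $1/\eta$. A deterministic quantity is called \emph{polynomial} if it lies in $[n^{-C_*},n^{C_*}]$, where $C_*$ is an arbitrary fixed constant on which all other constants may depend. We do not assume that $N$ is polynomial. For random $X$ and deterministic $A>0$, we write $X\prec A$ if
\[
\|X\|_{L^p}\le C_{p,\eps}\,n^\eps A\qquad\text{for all }p\ge1,\ \eps>0,
\]
uniformly in $N$, $n$, $E\in\R$, $t\in[N]$ and the blocks and scales involved. This implies $\P(|X|>n^\eps A)=O(n^{-D})$ for all $\eps,D>0$. The relation is preserved under maxima of polynomially many terms. By Minkowski's inequality, it is also preserved under averages and under convolution in $E$ with a kernel of bounded $L^1$ norm.

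The first estimate says that cutting a block into smaller ones is cheap.

\begin{prop}\label{prop:cut}
Let $\ell\le L$ be scales, and let $\ell$ and $\eta$ be polynomial. For an $L$-block $J_0$,
\[
\av\Bigl|r_{J_0}(E,\eta)-\frac\ell L\sum_{J\subseteq J_0}r_J(E,\eta)\Bigr|\prec\frac1{\ell\eta},
\]
where the sum is over $\ell$-blocks.
\end{prop}

The second says that the blocks behave as if their spectra were shifted independently. A \emph{statistic} of the block $J$ is a random function $X_J(E)=\Phi(H_J-E)$, where $\Phi$ is a deterministic real function on Hermitian matrices. We require that $\sup|\Phi|$ and the Lipschitz constant of $\Phi$ in operator norm be at most $n^{C_*}$.

\begin{prop}\label{prop:avg}
Fix $\delta>0$. Let $\ell,\sigma,B,A,A'$ be polynomial, with
\begin{equation}\label{eq:sigma}
\sigma\le n^{-\delta}\ell^{-1/\beta}.
\end{equation}
Let $\mathcal J$ be a family of $B$ distinct $\ell$-blocks, with statistics satisfying $X_J(E)\prec A$. Put $\bar X_J=X_J*\kappa_\sigma$.
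\begin{enumerate}
\item[(a)] $\sum_{J\in\mathcal J}(X_J-\bar X_J)(E)\prec A\sqrt B$.
\item[(b)] If $X_J\ge0$ and $\bar X_J(E)\prec A'$, then $\sum_{J\in\mathcal J}X_J(E)\prec A+BA'$.
\end{enumerate}
\end{prop}

An induction on the scale combines these two into an a priori bound. Let $C_1=2+3\beta/(\beta-1)$.

\begin{prop}\label{prop:apriori}
Fix $0<\eps<1$. Let $J$ be an $\ell$-block with $\ell$ polynomial. Then
\begin{equation}\label{eq:UI}
\av\bigl(r_J(E,\eta)-n^{C_1\eps}\bigr)_+\prec n^{-\eps}\qquad\text{for }\eta\ge4n^{2\eps}/\ell .
\end{equation}
\end{prop}

For $\eta\ge1/\ell$, \eqref{eq:P} and \eqref{eq:UI} give $\rho_J(E,\eta)\le4n^{2\eps}\rho_J(E,4n^{2\eps}\eta)\prec n^{(C_1+2)\eps}$. Since $\eps$ is arbitrary,
\begin{equation}\label{eq:wegner}
\rho_J(E,\eta)\prec1\qquad\text{for }\eta\ge1/\ell .
\end{equation}

\subsection{Proof of Theorem \ref{thm:quant}}

For (a), take $n=N$. By \eqref{eq:P} and \eqref{eq:wegner}, the interval of length $1/N$ centered at $E$ contains at most $4\rho_N(E,1/N)\prec1$ eigenvalues. A union bound over a grid of mesh $1/N$ finishes the proof.

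For (b), take $n=1/\eta\le N$. Let $\ell_0$ be the scale in $[n,2n)$, let $L$ be the largest scale not exceeding $n^3$, and fix an $L$-block $J_0$. For an $\ell_0$-block $J$, put $D_J=\ell_0\rho_J$. For an $\ell$-block $J$ with $\ell_0<\ell\le L$ and with halves $J',J''$, put
\[
D_J=\ell\bigl(\rho_J-\tfrac12\rho_{J'}-\tfrac12\rho_{J''}\bigr).
\]
The sum of $D_J$ over all these blocks inside $J_0$ telescopes to $L\rho_{J_0}$. By \eqref{eq:wegner} and Proposition \ref{prop:cut}, we have $D_J(E,s)\prec n$ for $\eta\le s\le1$.

Consider the statistics $X_J(E)=D_J(E,\eta)-D_J(E,2\eta)\prec n$. Fix $\delta>0$, and at scale $\ell$ take $\sigma=n^{-\delta}\ell^{-1/\beta}$. Then $\bar X_J\prec n\eta/\sigma=1/\sigma$. This follows from \eqref{eq:low} if $\sigma\ge\eta$, and from $\bar X_J\prec n$ otherwise. Proposition \ref{prop:avg}(a), applied to the $\ell$-blocks in $J_0$, gives
\[
\frac1L\sum_{J}X_J(E)\prec\frac nL\sqrt{\frac L\ell}+\frac1{\ell\sigma}\le\sqrt{\frac nL}+n^{\delta-1+1/\beta},
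\]
where we used $\ell\ge n$. There are $O(\log n)$ scales, so the same bound holds for $\rho_{J_0}(E,\eta)-\rho_{J_0}(E,2\eta)$.

Now average over $J_0$. By Proposition \ref{prop:cut}, passing from this average to $\rho_N$ costs $n/L\le\sqrt{n/L}$. Moreover $\sqrt{n/L}\le(N\eta)^{-1/2}+2\eta$. Therefore
\[
\rho_N(E,\eta)-\rho_N(E,2\eta)\prec(N\eta)^{-1/2}+\eta^{1-1/\beta-\delta}.
\]
The left side is $O(n^2)$-Lipschitz in $E$, so a grid of mesh $n^{-3}$ gives the same bound for the supremum over $|E|\le n$. Taking $\delta$ small and $\beta$ close to $\alpha$ completes the proof. \qed

\subsection{Proof of Theorem \ref{thm:local}}\label{sec:mainproof}

Let $\eta_N$ be the largest power of $1/2$ not exceeding $N^{-1+\eps/2}$. For $\eta\ge\eta_N$ we have $(N\eta)^{-1/2}\le2\eta^{\eps/4}$. Summing Theorem \ref{thm:quant}(b) over dyadic values of $\eta$, we find $c>0$ such that
\begin{equation}\label{eq:cauchy}
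\E\sup_{|E|\le R+1}|\rho_N(E,\eta)-\rho_N(E,\eta_0)|\le C\eta_0^c
\end{equation}
for all powers $\eta,\eta_0$ of $1/2$ with $\eta_N\le\eta\le\eta_0\le1/(R+1)$.

For fixed $\eta$, the global law shows that $\rho_N(\cdot,\eta)\to\nu*P_\eta$ locally uniformly, almost surely. By Fatou's lemma, \eqref{eq:cauchy} also holds for $\nu*P_\eta-\nu*P_{\eta_0}$. Hence, almost surely, $\nu*P_{2^{-j}}$ converges locally uniformly as $j\to\infty$. Its limit $\rho$ is continuous and is the density of $\nu$. Take $\eta=\eta_N$ in \eqref{eq:cauchy}, and let $N\to\infty$ and then $\eta_0\to0$. This yields
\begin{equation}\label{eq:smoothlaw}
\sup_{|E|\le R+1}|\rho_N(E,\eta_N)-\rho(E)|\to0\qquad\text{in probability.}
\end{equation}

It remains to remove the smoothing. By \eqref{eq:smoothlaw}, the variables $\Gamma_N=1+\sup_{|E|\le R+1}\rho_N(E,\eta_N)$ are tight. By \eqref{eq:P}, we have $\mu_N([E-s,E+s])\le C\Gamma_Ns$ for $|E|\le R$ and $s\ge\eta_N$. So for any interval $I\subseteq[-R,R]$,
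\[
\Bigl|\mu_N(I)-\int_I\rho_N(E,\eta_N)\,dE\Bigr|\le\sum_{E\in\partial I}\int\min\Bigl(1,\frac{\eta_N}{|x-E|}\Bigr)\mu_N(dx)\le C\Gamma_N\eta_N\log N .
\]
Since $\eta_N\log N=o(N^{-1+\eps})$, the theorem follows from \eqref{eq:smoothlaw}. \qed

\subsection{Organization of the paper}

Propositions \ref{prop:cut}, \ref{prop:avg} and \ref{prop:apriori} are proved in Sections \ref{sec:cut}, \ref{sec:avg} and \ref{sec:apriori}. Section \ref{sec:vec} contains the proof of Theorem \ref{thm:vec}.

\section{Approximation by block diagonal matrices}\label{sec:cut}

Let $d(x,y)$ be the cyclic distance on $[N]$, and let $\|\cdot\|_{\tr}$ be the trace norm. For a block $J$, put
\[
W_J=\sum_{x\in J}\Bigl(\sum_{y\ne x}|H(x,y)|^2\Bigr)^{1/2}.
\]
By \eqref{eq:H}, $|H(x,y)|\le(|u_x|+|u_y|)/d(x,y)$. Bounding the $\ell^2$ norm by the $\ell^\beta$ norm and using Lemma \ref{lem:input}(a), we obtain
\begin{equation}\label{eq:W}
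\E W_J\le C|J| .
\end{equation}

\begin{lemma}\label{lem:rank}
Let $J$ be an $\ell$-block, let $J'\subseteq[N]\setminus J$, and let $k\ge1$ be an integer. The $J\times J'$ submatrix of $H$ is the sum of a matrix of rank at most $Ck\log(2\ell)$ and a matrix of trace norm at most $2^{-k}W_J$.
\end{lemma}

\begin{proof}
Partition $J$ into $O(\log(2\ell))$ intervals $V$, growing geometrically away from the two ends of $J$, such that $\operatorname{diam}V\le\frac14d(V,[N]\setminus J)$. Write $\omega_x=\e(x/N)$, so that $4d(x,y)\le N|\omega_x-\omega_y|\le2\pi d(x,y)$. Fix $x_0\in V$. For $x\in V$ and $y\in J'$, the ratio $\zeta=(\omega_x-\omega_{x_0})/(\omega_y-\omega_{x_0})$ satisfies $|\zeta|\le1/2$. By \eqref{eq:H},
\[
H(x,y)=-\frac{2i\,\omega_x(u_y-u_x)}{N(\omega_y-\omega_{x_0})}\sum_{s=0}^{k-1}\zeta^s+\zeta^kH(x,y).
\]
The first term has rank at most $2k$ on $V\times J'$. For the second, note that the trace norm of a matrix is at most the sum of the Euclidean norms of its rows.
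\end{proof}

\subsection{Proof of Proposition \ref{prop:cut}}

Consider the resolvent of a Hermitian matrix at $E+i\eta$. A Hermitian perturbation of rank $m$ changes it by at most $2m/\eta$ in trace norm. A Hermitian perturbation of trace norm $w$ changes it by at most $w/\eta^2$.

Detach the $\ell$-blocks of $J_0$ one at a time. For the block $J$, use Lemma \ref{lem:rank} with $k=k_J=\lceil\log_2(2+W_J/\eta)\rceil$. Taking imaginary parts of the resolvents gives
\[
\Bigl\|P_\eta(H_{J_0}-E)-\sum_{J\subseteq J_0}P_\eta(H_J-E)\Bigr\|_{\tr}\le\frac{C\log(2\ell)}\eta\sum_{J\subseteq J_0}k_J .
\]
By \eqref{eq:W} and Markov's inequality, $\|k_J\|_{L^p}\le C_p\log n$. So the right side is $\prec L/(\ell\eta)$. Since $(v_t)$ is an orthonormal basis, $\sum_t|\langle v_t,Mv_t\rangle|\le\|M\|_{\tr}$ for every matrix $M$. Dividing by $L$ proves the proposition. \qed

\section{Spectral averaging by the first diagonals}\label{sec:avg}

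In this section we prove Proposition \ref{prop:avg}. All quantities in its statement are polynomial, so we may assume that $n$ is large.

\subsection{An arithmetic estimate}

Fix $\eps>0$ and let $K\ge n^\eps$ be an integer. Call $\theta$ \emph{good} if $\|h\theta\|_\T\ge n^\eps/K$ for all integers $1\le h\le n^\eps$. Call $\theta_1,\dots,\theta_m$ \emph{separated} if $\|\theta_j\pm\theta_{j'}\|_\T\ge n^\eps/K$ for all $j\ne j'$ and both signs.

\begin{lemma}\label{lem:arith}
Fix integers $m,d\ge1$ and $C_2>0$, and let $n$ be large. Let $\theta_1,\dots,\theta_m$ be good and separated. For $\xi=(\xi_{j,s})\in\C^{md}$ with $|\xi|\le n^{C_2}$, put
\begin{equation}\label{eq:y}
y_k=\mathrm{Re}\sum_{j=1}^m\sum_{s=0}^{d-1}\overline{\xi_{j,s}}\,(k/K)^s\,\e(k\theta_j).
\end{equation}
Then $\sum_{k=1}^K\|y_k\|_\T^2\ge n^{-\eps}K\min(1,|\xi|^2)$.
\end{lemma}

\begin{proof}
\emph{Step 1: the size of $y$.} Let $Q_j(x)=\sum_s\overline{\xi_{j,s}}x^s$. Then $y_k^2$ equals $\frac12\sum_j|Q_j(k/K)|^2$ plus boundedly many terms $Q(k/K)\e(k\vartheta)$. In each of these, $Q$ is a polynomial of bounded degree with coefficients $O(|\xi|^2)$, and $\|\vartheta\|_\T\ge n^\eps/K$. Summation by parts shows that such a term contributes $O(Kn^{-\eps}|\xi|^2)$ to the sum over $1\le k\le K/2$. Comparing the main term with its integral, we get $\sum_{1\le k\le K/2}y_k^2\ge cK|\xi|^2$. Since $|y_k|\le C|\xi|$ for $1\le k\le K$, it follows that
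\begin{equation}\label{eq:size}
\sum_{1\le k\le K/2}\min(1,y_k^2)\ge cK\min(1,|\xi|^2).
\end{equation}

\emph{Step 2: an approximate period.} Let $M=2md$, $\gamma=n^{-\eps/(4M)}$ and $\gamma_1=\gamma^{1/(2m)}$. Choose an integer $r$, independent of $n$, with $\gamma_1^{r/2}\le n^{-C_2-1}$. Put $r'=(r+1)M$ and $q_0=\lfloor K/(2r')\rfloor$. We claim that some integer $1\le q\le q_0$ satisfies
\begin{equation}\label{eq:q}
\gamma\le\|q\theta_j\|_\T\le\gamma_1\qquad\text{for all }j .
\end{equation}
By the pigeonhole principle, at least $q_0\lceil1/\gamma_1\rceil^{-m}-1\ge c\sqrt\gamma\,q_0$ values of $q$ satisfy all the upper bounds. By the Erd\H os--Tur\'an inequality \cite[Chapter 2, Theorem 2.5]{KN}, the discrepancy of $(q\theta_j)_{1\le q\le q_0}$ modulo $1$ is at most
\[
Cn^{-\eps}+\frac C{q_0}\sum_{1\le h\le n^\eps}\frac1{h\|h\theta_j\|_\T}\le Cn^{-\eps}\log n\le\gamma .
\]
So at most $3m\gamma q_0$ values of $q$ violate a lower bound. This proves the claim.

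\emph{Step 3: differencing.} Fix $1\le k\le K/2$ and let $z_l=y_{k+lq}$ for $l\ge0$. Let $\nabla$ be the forward difference operator. The sequence $z$ is annihilated by $\prod_\mu(\nabla-\mu)$, where $\mu$ runs over the $M$ numbers obtained by repeating each $\e(\pm q\theta_j)-1$ exactly $d$ times. By \eqref{eq:q}, $\gamma\le|\mu|\le2\pi\gamma_1$. Hence the numbers $g_l=(\nabla^lz)_0$ satisfy a recurrence
\[
g_{l+M}=\sum_{s=0}^{M-1}\chi_sg_{l+s},\qquad\sum_s|\chi_s|\le\sqrt{\gamma_1},\qquad|\chi_0|\ge\gamma^M .
\]
Put $V_l=\max_{0\le s<M}|g_{l+s}|$. Reading the recurrence forwards and backwards gives
\[
V_{l+1}\le V_l,\qquad V_{l+M}\le\sqrt{\gamma_1}\,V_l,\qquad V_{l+1}\ge\tfrac12\gamma^MV_l .
\]
Since $|y_k|\le V_0\le Cn^{C_2}$, we have $V_{rM}\le1/2$. Let $l\le rM$ be the first index with $V_l\le1/2$. Then $V_l\ge\frac14\gamma^M\min(1,|y_k|)$.

For $0\le s<M$ we have $|g_{l+s}|=\|g_{l+s}\|_\T$. Also, $g_{l+s}$ is an integer combination of $z_0,\dots,z_{r'}$ with bounded coefficients. Consequently
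\[
\gamma^{2M}\min(1,y_k^2)\le C\sum_{s=0}^{r'}\|y_{k+sq}\|_\T^2 .
\]
All indices on the right are at most $K$. Sum over $k$, and use \eqref{eq:size} and $\gamma^{2M}=n^{-\eps/2}$.
\end{proof}

\subsection{Smoothing one factor in a product}

Let $\ell,\sigma,\delta$ be as in Proposition \ref{prop:avg}, and fix $0<\eps\le\delta/10$. Set
\[
K=\lfloor n^{-\eps}N/\ell\rfloor,\qquad x_J=\min J,\qquad\theta_J=x_J/N .
\]

\begin{lemma}\label{lem:product}
Suppose that $N\ge n^{10\eps}\ell$. Fix $m\ge1$ and $D>0$. Let $Y_1,\dots,Y_m$ be statistics of $\ell$-blocks $J_1,\dots,J_m$ for which $\theta_{J_1},\dots,\theta_{J_m}$ are good and separated. Then, uniformly in $E$,
\[
\E\Bigl[(Y_1-Y_1*\kappa_\sigma)(E)\prod_{j=2}^mY_j(E)\Bigr]=O(n^{-D}).
\]
\end{lemma}

\begin{proof}
Condition on $b_0$ and on $(b_k)_{k>K}$. All bounds below are uniform in their values.

\emph{Step 1: reduction to bounded dimension.} By \eqref{eq:Sigma}, the submatrix of $\Sigma_k$ on an $\ell$-block $J$ equals $\e(k\theta_J)Z(k/N)$, where
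\[
Z(\tau)_{xx}=(1-\tau)\,\e(\tau(x-x_J)),\qquad Z(\tau)_{xy}=\frac{\e(\tau(y-x_J))-\e(\tau(x-x_J))}{N(1-\e((y-x)/N))}\quad(x\ne y).
\]
We have $Z(0)=I$, and the $s$th derivative of $Z$ has entries $O(\ell^s)$ on $[0,1]$. Since $\ell K/N\le n^{-\eps}$, Taylor's formula gives, for any fixed $d$ and $1\le k\le K$,
\[
Z(k/N)=\sum_{s=0}^{d-1}(k/K)^sM_s+O(n^{-\eps d})\quad\text{entrywise}.
\]
Here $M_0=I$, and the matrices $M_s$, which depend on $J$, have bounded entries. Define $w\in\C^{md}$ by
\[
w_{j,s}=\sum_{k=1}^K\mathring b_k\,(k/K)^s\,\e(k\theta_{J_j}).
\]
By Lemma \ref{lem:input}(a), $\E|w|\le C$ and
\[
H_{J_j}=H_j^0+\sum_{s=0}^{d-1}\bigl(w_{j,s}M_s+\overline{w_{j,s}}M_s^*\bigr)+\mathcal R_j,\qquad\E\|\mathcal R_j\|\le C\ell^2n^{-\eps d},
\]
where $H_j^0$ is determined by the conditioning. For $d$ large enough, dropping the remainders $\mathcal R_j$ changes the expectation in the lemma by $O(n^{-D})$.

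After this is done, $\prod_{j=1}^mY_j(E)=G(w)$, where $G$ has supremum and Lipschitz constant at most $n^C$. Replacing $E$ by $E-s$ in the first factor amounts to adding $s/2$ to $w_{1,0}$. Let $\mathsf m$ be the law of $w$, and let $\mathsf k$ be the image of $\kappa_\sigma(s)\,ds$ under the map sending $s$ to this displacement. We have to bound $\int G\,d\lambda$ for the signed measure $\lambda=\mathsf m-\mathsf m*\mathsf k$. Note that $\int(1+|w|)\,d|\lambda|\le C$.

\emph{Step 2: Fourier inversion.} Identify $\C^{md}$ with $\R^{2md}$, and let $\Lambda=n^{C_2}$. Multiply $G$ by the cutoff $\min(1,(2-|w|/\Lambda)_+)$. Then mollify at scale $1/\Lambda$, using a Schwartz function of integral one whose Fourier transform is supported in the unit ball. These operations change $\int G\,d\lambda$ by $O(n^C/\Lambda)$, which is $O(n^{-D})$ if $C_2$ is large. The Fourier transform of the new function is supported in $\{|\xi|\le\Lambda\}$ and is bounded by a power of $n$. On the other hand,
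\[
\hat\lambda(\xi)=\hat{\mathsf m}(\xi)\bigl(1-\hat\kappa(\sigma\,\mathrm{Re}\,\xi_{1,0}/2)\bigr)
\]
vanishes for $|\xi|\le1/\sigma$. It therefore suffices to prove that
\begin{equation}\label{eq:char}
|\hat{\mathsf m}(\xi)|\le\exp(-cn^{8\eps})\qquad\text{for }1/\sigma\le|\xi|\le\Lambda .
\end{equation}

\emph{Step 3: the characteristic function.} With $y_k$ as in \eqref{eq:y}, we have $\hat{\mathsf m}(\xi)=\prod_{k=1}^K\E\,\e(\mathring b_ky_k)$. Moreover,
\[
|\E\,\e(\mathring b_ky_k)|^2=\E\cos(2\pi b^*y_k)\le1-8\,\E\|b^*y_k\|_\T^2 .
\]
On the event $\{|b^*|\le1\}$, apply Lemma \ref{lem:arith} to $b^*\xi$. Together with Lemma \ref{lem:input}(b), this gives
\[
\E\sum_{k=1}^K\|b^*y_k\|_\T^2\ge cn^{-\eps}\frac KN\min(\sigma^{-\beta},N)\ge cn^{-2\eps}\,\frac{\min(\sigma^{-\beta},N)}\ell\ge cn^{8\eps}.
\]
The last step uses \eqref{eq:sigma} and $N\ge n^{10\eps}\ell$. This proves \eqref{eq:char}.
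\end{proof}

\subsection{Proof of Proposition \ref{prop:avg}}

Fix an even integer $p$ and $0<\eps\le\delta/10$. It is enough to prove both bounds in $L^p$ with an extra factor $Cn^{11\eps}$. If $N<n^{10\eps}\ell$, then $B\le n^{10\eps}$ and the triangle inequality suffices. So assume that $N\ge n^{10\eps}\ell$.

The points that are not good lie in $O(n^{2\eps})$ arcs of length at most $2n^\eps/K\le4n^{2\eps}\ell/N$. The points $\theta_J$ are at least $\ell/(2N)$ apart. Hence $\theta_J$ is good for all but $O(n^{4\eps})$ blocks. These exceptional blocks contribute $O(n^{5\eps}A)$ in $L^p$ to either sum, and we discard them.

Divide the remaining blocks into $O(n^{2\eps})$ classes, according to whether $\theta_J\le1/2$ and according to the position of $J$ among the $\ell$-blocks modulo $\lceil4n^{2\eps}\rceil$. If $\theta,\theta'$ lie in the same half of $[0,1]$, then $\|\theta\pm\theta'\|_\T\ge|\theta-\theta'|$. So the points $\theta_J$ within a class are separated. It remains to bound the sum over one class, with an extra factor $Cn^\eps$. Powers of $X_J$, $\bar X_J$ and $X_J-\bar X_J$ up to order $p$ are statistics of $J$ for a larger $C_*$, so Lemma \ref{lem:product} applies to them. We take $D$ so large that all errors $O(n^{-D})$ below are negligible even after summation.

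(a) Expand $\E(\sum_J(X_J-\bar X_J))^p$. A term in which some block occurs exactly once is $O(n^{-D})$ by Lemma \ref{lem:product}. There are $O(B^{p/2})$ other terms, and each is $O((n^\eps A)^p)$ by H\"older's inequality. This proves (a).

(b) Expand $\E(\sum_JX_J)^p$, and consider a term with distinct blocks $J_1,\dots,J_m$ of multiplicities $k_1,\dots,k_m$. Outside an event of probability smaller than any power of $1/n$, we have $0\le X_{J_j}\le n^\eps A$ for all $j$. Hence
\[
\E\prod_jX_{J_j}^{k_j}\le(n^\eps A)^{p-m}\,\E\prod_jX_{J_j}+O(n^{-D}).
\]
By Lemma \ref{lem:product}, we may replace the factors $X_{J_j}$ on the right by $\bar X_{J_j}$, one at a time. H\"older's inequality then bounds the term by $Cn^{\eps p}A^{p-m}(A')^m$. There are $O(B^m)$ terms with $m$ distinct blocks, so the total is at most $Cn^{\eps p}(A+BA')^p$. \qed

\section{Induction on the scale}\label{sec:apriori}

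In this section we prove Proposition \ref{prop:apriori}. Reducing $\eta$ by a factor $B$ can increase a local density by the same factor, but only at a fraction of about $1/B$ of the energies. Proposition \ref{prop:avg}(b) shows that averaging over $B$ blocks recovers this loss. The following lemma lets us carry a small exceptional part through the argument.

\begin{lemma}\label{lem:split}
Let $0<\eta\le\sigma$ and $y>0$. Let $f$ and $g$ be the convolutions of a nonzero finite positive measure with $P_\eta$ and $P_\sigma$, respectively. Put $f^\flat=f\min(1,2y/g)$ and $f^\sharp=f-f^\flat$. Then
\begin{align*}
0\le f^\flat&\le\frac{2\sigma}\eta\,y,&|f^\flat*\kappa_\sigma(E)|&\le Cy,\\
0\le f^\sharp&\le\frac\sigma\eta\,(g-y)_+,&|f^\sharp*\kappa_\sigma(E)|&\le C\sum_{j\in\Z}\frac{(g(E+j\sigma)-y)_+}{1+j^2}.
\end{align*}
\end{lemma}

\begin{proof}
The bounds on the left follow from $f\le(\sigma/\eta)g$. Let $I$ be the interval of length $\sigma$ centered at a point $E'$. Since $|(\log g)'|\le1/\sigma$, we have $g(E')/2\le g\le2g(E')$ on $I$. By \eqref{eq:P}, $\int_If\le4\sigma f*P_\sigma(E')\le8\sigma g(E')$. Therefore
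\[
\int_If^\flat\le32\sigma y,\qquad\int_If^\sharp\le8\sigma\,(g(E')-y)_+ .
\]
Apply this with $E'=E+j\sigma$ for $j\in\Z$, and use the decay of $\kappa$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:apriori}}

We may assume that $n$ is large. Let $B$ be the power of $2$ in $[n^\eps,2n^\eps)$, and let $Y=B^{C_1-1}$. We prove the following by induction on $k\ge0$: for every $0<\eps'<1$, uniformly over scales $L\le YB^k$ and $L$-blocks $J_0$,
\begin{equation}\label{eq:ind}
\av\bigl(r_{J_0}(E,B^2/L)-n^{\eps'}Y\bigr)_+\prec B^{-1}.
\end{equation}
For $k=0$ the left side vanishes, because $r_{J_0,t}\le L/B^2\le Y$.

Suppose that the statement holds for $k$, and let $Y<L\le YB^{k+1}$. Put
\[
\ell=L/B,\qquad\eta=B^2/L=B/\ell,\qquad\sigma=B\eta=B^2/\ell,\qquad y=n^{\eps'/2}Y .
\]
Since $\ell>Y/B=B^{3\beta/(\beta-1)}$, we have $\sigma\ell^{1/\beta}\le1/B$. Thus \eqref{eq:sigma} holds with $\delta=\eps$. This is the step at which the restriction $\alpha>1$ is essential.

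For each of the $B$ blocks $J\subseteq J_0$ of scale $\ell$ and each $t$, use Lemma \ref{lem:split} to write $r_{J,t}(\cdot,\eta)=f^\flat_{J,t}+f^\sharp_{J,t}$. Both parts are statistics of $J$, and so is $\av f_J^\sharp$.

For the first part, apply Proposition \ref{prop:avg}(b) with $A=By$ and $A'=y$. This gives $B^{-1}\sum_Jf^\flat_{J,t}(E)\prec y$, uniformly in $t$. This variable is at most $2By$, and it exceeds $n^{\eps'/2}y=n^{\eps'}Y$ with probability $O(n^{-D})$ for every $D$. Hence
\begin{equation}\label{eq:flat}
\av\Bigl(\frac1B\sum_Jf^\flat_J(E)-n^{\eps'}Y\Bigr)_+\prec B^{-1}.
\end{equation}

For the second part, the induction hypothesis gives $\av(r_J(E,\sigma)-y)_+\prec B^{-1}$. By Lemma \ref{lem:split}, $\av f_J^\sharp\prec1$ and $(\av f_J^\sharp)*\kappa_\sigma\prec B^{-1}$. Proposition \ref{prop:avg}(b) with $A=1$ and $A'=B^{-1}$ yields
\begin{equation}\label{eq:sharp}
\frac1B\sum_J\av f_J^\sharp(E)\prec B^{-1}.
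\end{equation}

Finally, Proposition \ref{prop:cut} gives $\av|r_{J_0}(E,\eta)-B^{-1}\sum_Jr_J(E,\eta)|\prec1/(\ell\eta)=B^{-1}$. Together with \eqref{eq:flat} and \eqref{eq:sharp}, this proves \eqref{eq:ind} for $k+1$.

Every polynomial scale is reached after at most $\lceil C_*/\eps\rceil$ steps. Taking $\eps'=\eps/2$ gives the bound in \eqref{eq:UI} for every $\ell$-block at $\eta=B^2/\ell\le4n^{2\eps}/\ell$. For larger $\eta$, the function $r_J(\cdot,\eta)$ is the convolution of $r_J(\cdot,B^2/\ell)$ with a probability density. The bound then follows from Jensen's and Minkowski's inequalities. \qed

\section{Delocalization of eigenvectors}\label{sec:vec}

In this section we prove Theorem \ref{thm:vec}. By \eqref{eq:P}, if $I$ is the interval of length $\eta$ centered at $E$, then
\begin{equation}\label{eq:mass}
\sum_{j:\lambda_j\in I}|\psi_j(t)|^2\le4\eta\,r_{N,t}(E,\eta).
\end{equation}

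\subsection{Proof of part (a)}

Take $n=N$, $\eps_1=\eps/(C_1+3)$, $\eta=4N^{-1+2\eps_1}$ and $y=N^{C_1\eps_1}$. For large $N$ we have $\eta\le N^{-1+\eps}$ and $8\eta y\le N^{-1+2\eps}$.

Let $I$ be as in \eqref{eq:mass}. If $|\psi_j(t)|>N^{-1/2+\eps}$ for some $\lambda_j\in I$, then $r_{N,t}(E,\eta)>2y$, and so $r_{N,t}\le2(r_{N,t}-y)_+$. By \eqref{eq:mass} and Proposition \ref{prop:apriori},
\[
\frac1{N\eta}\sum_{j:\lambda_j\in I}\sum_t|\psi_j(t)|^2\1_{\{|\psi_j(t)|>N^{-1/2+\eps}\}}\le8\av\bigl(r_N(E,\eta)-y\bigr)_+\prec N^{-\eps_1}.
\]
Take a union bound over a grid of $O(N)$ such intervals covering $[-R,R]$. Each $I'\in\mathcal I_N$ is covered by at most $3|I'|/\eta$ of them. This proves (a) with $c=\eps_1/2$. \qed

\subsection{Proof of part (b)}

We need a version of Theorem \ref{thm:quant}(b) for the diagonal entries of the resolvent.

\begin{lemma}\label{lem:entry}
For every $0<\eps_0<1$ there are $c,C>0$ such that, for $N^{-1+\eps_0}\le\eta\le1/2$,
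\[
\E\sup_{|E|\le1/\eta}\av|r_N(E,\eta)-r_N(E,2\eta)|\le C\eta^c .
\]
\end{lemma}

\begin{proof}
Let $n=1/\eta$, which we may assume to be large. Then $N\ge n^{1+\eps_0}$. For a small $\eps_1>0$, choose scales $\ell\in[n^{1+3\eps_1},2n^{1+3\eps_1})$ and $L\in(\frac12n^{1+\eps_0},n^{1+\eps_0}]$, and put $\sigma=n^{-\eps_1}\ell^{-1/\beta}$. Since $\beta>1$, we can take $\eps_1$ so small that
\[
n^{C_1\eps_1}\sqrt{\ell/L}\le n^{-\eps_1},\qquad\eta/\sigma\le n^{-\eps_1}.
\]
Let $\tilde r$ be the average of $r_J$ over all $\ell$-blocks, and let $s\in\{\eta,2\eta\}$. By Proposition \ref{prop:cut},
\[
\av|r_N(E,s)-\tilde r(E,s)|\prec n^{-\eps_1}.
\]
Split $r_{J,t}(\cdot,s)$ into $\min(r_{J,t},n^{C_1\eps_1})$ and the excess. Apply Proposition \ref{prop:avg}(a) to the first part, separately for each $t$ and inside each $L$-block. Apply Proposition \ref{prop:apriori} to the excess. This gives
\[
\av\bigl|\tilde r(\cdot,s)-\tilde r(\cdot,s)*\kappa_\sigma\bigr|\prec n^{C_1\eps_1}\sqrt{\ell/L}+n^{-\eps_1}\le2n^{-\eps_1}.
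\]
Finally, by \eqref{eq:low} and \eqref{eq:wegner},
\[
\av\bigl|(\tilde r(\cdot,\eta)-\tilde r(\cdot,2\eta))*\kappa_\sigma\bigr|\le\frac\eta\sigma\,|h|*\av\tilde r(\cdot,\sigma)\prec n^{-\eps_1}.
\]
Hence $\av|r_N(E,\eta)-r_N(E,2\eta)|\prec n^{-\eps_1}$. A grid of mesh $n^{-3}$ gives the supremum over $E$.
\end{proof}

Let $\eta_N$ be as in Section \ref{sec:mainproof}, and let $\eta_0$ be the largest power of $1/2$ not exceeding $\min(\sqrt\delta,1/R)$. For large $N$ we have $N^{-1+\eps/3}\le\eta_N\le\eta_0$. Every $I\in\mathcal I_N$ is covered by at most $2|I|/\eta_N$ intervals of length $\eta_N$ with centers in $I$. Use \eqref{eq:mass} and the trivial bound $r_{N,t}(E,\eta_0)\le1/\eta_0$. For $|\mathcal S|\le\delta N$ we obtain
\[
\frac1{N|I|}\sum_{j:\lambda_j\in I}\sum_{t\in\mathcal S}|\psi_j(t)|^2\le\frac{8\delta}{\eta_0}+8\sup_{|E|\le R}\av|r_N(E,\eta_N)-r_N(E,\eta_0)| .
\]
The right side does not depend on $I$ or $\mathcal S$. Summing Lemma \ref{lem:entry} over dyadic values of $\eta$, we see that its expectation is at most $8\delta/\eta_0+C\eta_0^c$. This is bounded by a constant times a positive power of $\delta$, which proves (b). \qed

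\end{document}
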